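\documentclass[reqno,12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{open}[thm]{Open Problem}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{constr}[thm]{}

\newenvironment{pf}{\vskip 0.7em\par\noindent{\bf Proof.} }{\qed\vskip 0.7em\par}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Tan}{T_{\mathrm{an}}}
\newcommand{\Tanexp}{T_{\mathrm{an,exp}}}
\newcommand{\SCR}{\mathrm{SC}_{\R}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Fin}{Fin}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Schanuel's Conjecture and the Transfer Conjecture]{Schanuel's Conjecture and the Transfer Conjecture in O-minimal Exponential Fields}
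\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{03C64 (Primary), 11J81, 12L12, 12H05 (Secondary)}
\keywords{o-minimality, exponential fields, Schanuel's Conjecture, Transfer Conjecture}

\begin{abstract}
We consider o-minimal fields with a function $E$ such that $E'=E$ and $E(0)=1$. The Transfer Conjecture, which goes back to Berarducci and Servi, says that each of them is elementarily equivalent to the real exponential field. Berarducci and Gallinaro recently derived it from the real form of Schanuel's Conjecture. We prove the converse, so the two conjectures are equivalent.

The proof rests on an unconditional construction. We perturb the exponential of a nonstandard model by an arbitrary additive map, scaled by an infinitesimal, and show that the result is always o-minimal. For a suitable map it satisfies Schanuel's Conjecture.

The same construction refutes the corresponding transfer principle for Pfaffian functions: Legendre's relation between elliptic integrals and $\pi$ fails in some o-minimal field.
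\end{abstract}

\maketitle

\section{Introduction}

Wilkie's theorem that the real exponential field $\R_{\exp}$ is model complete and o-minimal \cite{Wil96} left open which axioms are needed to describe its theory, and with it Tarski's question whether the theory is decidable. Macintyre and Wilkie \cite{MW96} proved decidability assuming the real form of Schanuel's Conjecture:
\begin{quote}
($\SCR$) {\em If $a_1,\dots,a_n\in\R$ are linearly independent over $\Q$, then the field $\Q(a_1,\dots,a_n,e^{a_1},\dots,e^{a_n})$ has transcendence degree at least $n$.}
\end{quote}
The full conjecture is the same statement for complex numbers.

Berarducci and Servi \cite{BS04} found another sufficient condition for decidability, one that does not mention transcendence. Call an ordered field with a differentiable function $E$ an {\em EXP-field} if $E'=E$ and $E(0)=1$. Their condition is now known as the Transfer Conjecture \cite{Kra24}:
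\begin{quote}
(TC) {\em Every o-minimal EXP-field is elementarily equivalent to $\R_{\exp}$.}
\end{quote}
Definably complete EXP-fields are o-minimal, by Fornasiero and Servi \cite{FS10} and Hieronymi \cite{Hie13}. So TC says that the differential equation and the first-order supremum scheme axiomatize real exponentiation.

Krapp showed that the residue field of an o-minimal EXP-field is an elementary substructure of $\R_{\exp}$ \cite{Kra19}, and that under $\SCR$ the prime model of $\mathrm{Th}(\R_{\exp})$ embeds in every such field \cite{Kra24}. Recently, Berarducci and Gallinaro \cite{BG26} proved that $\SCR$ implies TC. These results leave open the possibility which made TC attractive, namely that it can be proved by tame geometry, without solving any problem of transcendence theory.

\medskip

Our aim is to determine the exact strength of TC. We show that {\em TC is equivalent to $\SCR$} (Theorem \ref{thm:transfer}). Already the transfer of existential sentences implies $\SCR$. If restricted sine and cosine are added to the language, transfer implies the full Schanuel Conjecture. Neither TC nor $\SCR$ is proved or refuted here.

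The equivalence comes from an unconditional result: {\em there is an o-minimal EXP-field which satisfies Schanuel's Conjecture} (Theorem \ref{thm:schanuel}). Zilber \cite{Zil05} constructed algebraically closed exponential fields with the Schanuel property, and Shkop \cite{Shk13} found real closed subfields of them with an increasing exponential. We know of no earlier o-minimal example.

For Pfaffian functions in general, transfer turns out to be false. In Theorem \ref{thm:legendre} we give three antiderivatives of algebraic functions whose values at $1$ satisfy a quadratic identity in $\R$ but not in some o-minimal field. The closest earlier result is due to Hrushovski and Peterzil \cite{HP07}. Using a structure of Lipshitz and Robinson \cite{LR06}, they found a functional equation which can be solved in an o-minimal field but not over $\R$. Our differential equations do have real solutions, and these generate an o-minimal structure, but the equations do not determine its theory.

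\medskip

The construction follows an idea of Glivick\'y and Kala \cite{GK}, who used it to violate Fermat's Last Theorem for a weak exponential. They keep a well-behaved nonstandard model in the background and use its exponential only as a tool. They choose a ``zero'' in each class of elements at finite distance, and build a second exponential from a freely chosen homomorphism. The new function obeys the usual laws, but its values satisfy different algebraic relations. We do this over the reals in Section \ref{sect:construction}. (Decompositions of exponentials along a valuation are also a main tool of \cite{Kuh00}.) The main work, in Section \ref{sect:omin}, is to prove that {\em every} choice of the homomorphism gives an o-minimal structure. It uses the method of Ax \cite{Ax71}, the tame pairs of van den Dries and Lewenberg \cite{DL95}, and an embedding argument of Ressayre \cite{Res93} and van den Dries, Macintyre and Marker \cite{DMM94}.

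\section{Preliminaries}

A set is {\em small} if its cardinality is at most $2^{\aleph_0}$, and {\em saturated} means $(2^{\aleph_0})^+$-saturated. Restricted functions are taken to be $0$ outside their domains. We write $\td$ for transcendence degree.

\begin{constr}{\bf O-minimal fields.}\label{omin}
We use the following standard facts. O-minimality is preserved by elementary equivalence. In an o-minimal expansion of a real closed field, a definably closed subset $M$ is an elementary substructure, and the type of an element over $M$ is determined by its cut. So if the language has size at most $\beta$, with $\beta$ infinite, the structure is $\beta^+$-saturated as soon as its order is.

Conversely, let $M$ be a small subset of a saturated ordered structure, and suppose that elements with the same cut over $M$ have the same type over $M$. By compactness, every $M$-definable subset of the line is then a finite union of points and intervals.

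Let $\Tan$ be the theory of the real field with all restricted analytic functions, and $\Tanexp$ the theory of its expansion by $\exp$. Both are o-minimal \cite{DMM94}, and their models are elementary extensions of the real structures. We write $M\gen{\vec a}$ for the definable closure of $M\cup\vec a$ in the sense of $\Tan$.

For $N\models\Tan$, let $\Fin(N)$ and $\Fin(N[i])$ be the sets of elements bounded in absolute value by an integer, and let $\st$ be the standard part map. The exponential $\exp z=e^z$ is defined on $\Fin(N[i])$. Let $v$ be the valuation of $N$ with valuation ring $\Fin(N)$, and $vM$ the value group of a subfield $M$. By \cite[Section 3]{DMM94}, if $M\prec N$ and $x\in N\setminus M$, then one of the following holds:
\begin{enumerate}[(V1)]
\item $vM\gen{x}=vM$;
\item $v(x-a)\notin vM$ for some $a\in M$, and for any such $a$ we have $vM\gen{x}=vM\oplus\Q\, v(x-a)$.
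\end{enumerate}
\end{constr}

\begin{constr}{\bf Hahn fields.}
Let $k\models\Tan$ and let $\Gamma$ be a divisible ordered abelian group containing $\Q$. The Hahn field $H=k((t^\Gamma))$ is ordered with $0<t<k^{>0}$. We denote its $t$-adic valuation by $w$ and the residue map onto $k$ by $\res$. The valued field $(H,w)$ is spherically complete, so it has no proper immediate extension.

The field $H$ is a model of $\Tan$ extending $k$, in which analytic functions are given by
\begin{equation}\label{taylor}
F(a+\epsilon)=\sum_j F^{(j)}(a)\,\epsilon^j/j!\qquad (a\in k,\ w(\epsilon)>0),
\end{equation}
and likewise in several variables. For $k=\R$ this is in \cite[Section 2]{DMM94}. In general, $k$ embeds in a Hahn field over $\R$ \cite[Section 3]{DMM94}. Then $H$ is a real closed subfield of a larger Hahn field over $\R$ and is closed under restricted analytic functions, so it is a model of $\Tan$ by \cite[Section 2]{DMM94}.
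\end{constr}

We recall the usual way of realizing cuts in $H$.

\begin{lm}\label{cuts}
Let $k$ and $\Gamma$ be saturated and let $M$ be a subfield of $H$. Let $M'\supseteq M$ be an ordered field with a valuation which extends $w|_M$ and has a convex valuation ring. Suppose that either
\begin{enumerate}[i)]
\item $M$ is small, or
\item $wM$ is small and $M'$ has the same residue field as $M$.
\end{enumerate}
Then the cut over $M$ of any $x\in M'$ is realized in $H$. In particular, $H$ is saturated.
\end{lm}

\begin{pf}
We may assume $x\notin M$. Suppose that $\{w(x-a); a\in M\}$ has no maximum. Take $y$ in the intersection of the nested balls $\{y\in H; w(y-a)\geq w(x-a)\}$. If $w(x-a')>w(x-a)$, then both $x-a$ and $y-a$ have the sign of $a'-a$. So $y$ realizes the cut.

Now let the maximum $\gamma$ be attained at $a$. If $\gamma\notin wM$, take $y=a\pm t^{\gamma'}$, where the sign is that of $x-a$ and $\gamma'\in\Gamma$ realizes the cut of $\gamma$ over $wM$. If $\gamma=w(b)$ with $b\in M$, then by maximality the residue $c$ of $(x-a)/b$ is not in the residue field of $M$. So we are in case i), and we take $y=a+bc'$, where $c'\in k$ realizes the cut of $c$ over that field.

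The last claim follows from i), since $w|_M$ extends to every ordered extension of $M$ by taking the convex hull of the valuation ring.
\end{pf}

\begin{constr}{\bf Tame pairs.}
A {\em tame pair} $(N,k)$ consists of models $k\prec N$ of $\Tan$, with $k\neq N$, such that each $x$ in the convex hull of $k$ has an element $\res x\in k$ with $|x-\res x|<k^{>0}$. The predicate $k$ and the map $\res$ belong to the language. The pair $(H,k)$ is an example.

We need two results. First, the trace on $k^n$ of a set definable in the $\Tan$-model $N$ is definable in $k$ \cite{MS94}. Second, the theory of tame pairs eliminates quantifiers once the $\Tan$-definable functions are named \cite{DL95}. So tuples in tame pairs $(N_1,k)$ and $(N_2,k)$ with the same $\Tan$-type over $k$ have the same type over $k$ in the language of pairs. This persists under additional structure on $k$:
\end{constr}

\begin{lm}\label{tame}
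Let $(N_1,k)$ and $(N_2,k)$ be tame pairs, and let $\vec a_1\in N_1^n$ and $\vec a_2\in N_2^n$ have the same $\Tan$-type over $k$. Then $(N_1,\tilde k,\vec a_1)\equiv(N_2,\tilde k,\vec a_2)$ for every expansion $\tilde k$ of $k$.
\end{lm}

\begin{pf}
The hypotheses are first-order properties of the combined structure $(N_1,N_2,\tilde k,\vec a_1,\vec a_2)$, so we may assume that it is saturated. Consider the $\Tan$-isomorphisms $k\gen{\vec b_1}\to k\gen{\vec b_2}$ over $k$ with $\vec b_1\mapsto\vec b_2$, for finite tuples $\vec b_j$ in $N_j$. They preserve $\res$ and the structure $\tilde k$. It suffices to show that they form a back-and-forth system.

Let $c\in N_1$. For each $\Tan$-formula $\varphi$, the set $\{\vec z\in k^m; N_1\models\varphi(\vec b_1,c,\vec z)\}$ is defined in $k$ by a formula $\varphi^*$ with parameters. The conditions
$$(\forall\vec z\in k^m)\bigl(\varphi(\vec b_2,y,\vec z)\leftrightarrow\varphi^*(\vec z)\bigr)$$
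on $y$ form a small set. They are finitely satisfiable in $(N_2,k)$, because $\vec b_1$ and $\vec b_2$ have the same type over $k$ in the language of pairs. Any realization is a suitable image of $c$. The other direction is symmetric.
\end{pf}

\begin{constr}{\bf Derivations.}\label{der}
Let $N$ be a model of $\Tan$ or of $\Tanexp$, and let $B$ be a basis of $N$ over $\R$ for the definable closure of that theory. Each element of $N$ has the form $F(\vec b)$, where $\vec b$ is a tuple of distinct elements of $B$ and $F$ is definable over $\R$ and $C^1$ near $\vec b$. Partial differentiation of $F$ gives derivations $\partial_b$ of $N$, for $b\in B$. They obey the chain rule for all $C^1$ functions definable over $\R$, and their common field of constants is $\R$ (see \cite{FK21}). We call them {\em analytic derivations} and extend them to $N[i]$, where the constants become $\CC$.

Ax's theorem \cite[Theorem 3]{Ax71} applied to these derivations gives the following. Let $N\models\Tanexp$ and $n\geq1$. If $u_1,\dots,u_n\in N+i\Fin(N)$ are $\Q$-linearly independent modulo $\CC$, then
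\begin{equation}\label{ax}
\td_{\CC}\CC(u_1,\dots,u_n,e^{u_1},\dots,e^{u_n})\geq n+1.
\end{equation}
\end{constr}

\section{General construction}\label{sect:construction}

Fix a model $P=\R\gen{t}$ of $\Tan$ generated by a positive infinitesimal $t$. A {\em background model} is a model $N\succeq P$ of $\Tan$. Fix also a {\em twist}, by which we mean an additive map $\lambda:\CC\to\CC$ that commutes with complex conjugation. No continuity is assumed.

The idea is that the equation $E'=E$ only compares values of $E$ at infinitely close points. So on each class of infinitely close points we may multiply $\exp$ by a constant. If these constants depend homomorphically on the class and are infinitely close to $1$, the functional equation and monotonicity survive as well.

\begin{constr}{\bf The restricted exponential.}
For a background model $N$ put
\begin{equation}\label{def:E}
E(z)=\exp\bigl(z+t\lambda(\st z)\bigr),\qquad z\in\Fin(N[i]).
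\end{equation}
This is a homomorphism which commutes with conjugation. For $x\in\Fin(N)$ we thus have $E(x)\in N$, and we define $C(x),S(x)\in N$ by $E(ix)=C(x)+iS(x)$.

For use in Section \ref{sect:legendre} we carry along two elliptic integrals, which are left untwisted:
$$f(x)=\int_0^x\frac{ds}{\sqrt{1+s^4}},\qquad g(x)=\int_0^x\frac{\sqrt{1+s^4}}{(1+s^2)^2}\,ds.$$
Let $N_\lambda$ be the ordered field $N$ with the restrictions of $E,C,S,f,g$ to $[-1,1]$. The remaining analytic functions, and $\exp$ in particular, are {\em not} part of $N_\lambda$.
\end{constr}

\begin{lm}\label{homog}
\begin{enumerate}[a)]
\item A $\Tan$-embedding over $P$ of one background model into another commutes with $E,C,S,f,g$ on finite elements.
\item Let $N,N'$ be saturated background models, and let tuples $\vec a$ in $N$ and $\vec a'$ in $N'$ have the same $\Tan$-type over $P$. Then they have the same type over $P$ in $N_\lambda$ and $N'_\lambda$.
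\end{enumerate}
\end{lm}

\begin{pf}
a) The embedding fixes $\R$ and $t$, and preserves $\st$ and all restricted analytic functions.

b) By saturation, the $\Tan$-isomorphisms $P\gen{\vec b}\to P\gen{\vec b'}$ over $P$ form a back-and-forth system. By a), they are partial isomorphisms between $N_\lambda$ and $N'_\lambda$.
\end{pf}

\begin{constr}{\bf The total exponential.}\label{total}
Now let the background model $N$ be a model of $\Tanexp$. Choose a $\Q$-subspace $O$ of ``zeroes'' with $N=O\oplus\Fin(N)$. Every $z\in N+i\Fin(N)$ is uniquely a sum $O_z+\delta_z$ with $O_z\in O$ and $\delta_z$ finite. We extend \eqref{def:E} by
\begin{equation}\label{def:tau}
\tau(z)=z+t\lambda(\st\delta_z),\qquad E(z)=\exp\tau(z).
\end{equation}
Let $\mathcal N$ be the expansion of $N_\lambda$ by the total function $E:N\to N$.
\end{constr}

\begin{lm}\label{laws}
The function $E$ is an increasing isomorphism from $(N,+)$ onto $(N^{>0},\cdot)$, and $E(x)>x$ for all $x\in N$. Moreover $E'=E$, $S'=C$, $C'=-S$, $E(0)=C(0)=1$ and $S(0)=0$.
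\end{lm}

\begin{pf}
The map $\tau$ is additive, with inverse $z\mapsto z-t\lambda(\st\delta_z)$. It fixes infinitesimals and moves every element infinitesimally, so it preserves signs on $N$. This gives the first claim, and also $E(x)\geq1+\tau(x)>x$. The derivatives are obtained from $E(z+\epsilon)=E(z)\exp\epsilon$, valid for infinitesimal $\epsilon$.
\end{pf}

\section{O-minimality}\label{sect:omin}

We show that $\mathcal N$ is o-minimal for every twist $\lambda$.

Lemma \ref{homog} b) suggests that types in $N_\lambda$ are determined by cuts. The difficulty is that $\st$ is not first-order, so we do not yet know that $N_\lambda$ is saturated. In an elementary extension, $\R$, $\st$ and $\lambda$ are replaced by a larger field $k$, a map $\res$ and a twist $\lambda^*$ of $k[i]$. The exponential is then given by $\lambda^*\circ\res$ in place of $\lambda\circ\st$. But these two maps agree on $\CC$, and away from $\CC$ Ax's method shows that there are no unexpected relations between exponentials. This will let us remove the difference by a field automorphism.

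We start with the first-order approximation to that automorphism. The proof is a variant of the one in \cite{Ax71}; for the use of such arguments to construct derivations, compare \cite{Kir10}.

\begin{lm}\label{defect}
Let $k\models\Tan$. Let $c:\Fin(k[i])\to k[i]$ be additive, vanish on $\CC$ and commute with conjugation. Then there is an $\R$-linear derivation $D$ of $k$ whose extension to $k[i]$ satisfies
\begin{align*}
D(e^z)/e^z-Dz&=c(z)&&\text{for } z\in\Fin(k[i]),\\
D(F(a))&=F'(a)\,Da&&\text{for } F\in\{f,g\},\ a\in\Fin(k).
\end{align*}
\end{lm}

\begin{pf}
Let $\Omega$ be the $k[i]$-vector space of K\"ahler differentials of $k[i]$ over $\CC$. Put
$$\omega_z=d(e^z)/e^z-dz,\qquad \eta_{F,a}=d(F(a))-F'(a)\,da.$$
The map $z\mapsto\omega_z$ is additive and vanishes on $\CC$. We claim that if $z_1,\dots,z_n$ are $\Q$-linearly independent modulo $\CC$, then the $\omega_{z_j}$ are linearly independent modulo the span of all $\eta_{F,a}$.

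Suppose not. Take a relation
\begin{equation}\label{relation}
\sum_j c_j\omega_{z_j}=\sum_l b_l\,\eta_{F_l,a_l}
\end{equation}
in which the $\eta_{F_l,a_l}$ are linearly independent, some $c_j$ equals $1$, and as few $c_j$ as possible are non-zero. An analytic derivation $\partial$ acts on $\Omega$ by $L_\partial(a\,db)=(\partial a)\,db+a\,d(\partial b)$. Since $F'$ is an algebraic function, $d(F'(a))=F''(a)\,da$. Therefore
$$L_\partial\omega_z=d\bigl(\partial(e^z)/e^z-\partial z\bigr)=0,\qquad
L_\partial\eta_{F,a}=d\bigl(\partial(F(a))-F'(a)\partial a\bigr)=0.$$
Applying $L_\partial$ to \eqref{relation} gives a relation with coefficients $\partial c_j$ and $\partial b_l$. By minimality all $\partial c_j$ vanish, and then so do all $\partial b_l$. Thus $c_j,b_l\in\CC$. With $y_j=e^{z_j}$, the relation becomes
\begin{equation}\label{relation2}
\sum_j c_j\,dy_j/y_j=du-\sum_l b_lF_l'(a_l)\,da_l
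\end{equation}
for some $u\in k[i]$. It holds already in a finitely generated field over $\CC$, which is the function field of a smooth projective variety $V$.

Consider the smooth projective curve with affine equation $y^2=1+x^4$. The form $f'(x)\,dx=dx/y$ is regular on it. The form $g'(x)\,dx=y\,dx/(1+x^2)^2$ has poles only over $x=\pm i$. Its residues there are zero, because the logarithmic derivative $2x^3/(1+x^4)-2/(x\pm i)$ of $y/(x\pm i)^2$ vanishes at $x=\pm i$. So both forms are locally differentials of meromorphic functions.

Each $F_l'(a_l)\,da_l$ is the pullback of one of these forms by a rational map from $V$, and such a map is regular at the general point of every prime divisor $Z$. Taking residues of \eqref{relation2} along $Z$, we get $\sum_jc_j\ord_Z(y_j)=0$ for all $Z$. This linear system has integer coefficients, so it has a non-zero integer solution $(m_j)$. Then $\prod_jy_j^{m_j}$ has no zeros or poles and lies in $\CC$. Hence every analytic derivation kills $\sum_jm_jz_j$, and so $\sum_j m_jz_j\in\CC$. This contradiction proves the claim.

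By the claim, there is a linear functional on $\Omega$ which sends each $\omega_z$ to $c(z)$ and each $\eta_{F,a}$ to $0$. It corresponds to a $\CC$-linear derivation $D_0$ of $k[i]$ satisfying the required equations. The derivation $z\mapsto\overline{D_0\overline z}$ satisfies them too. The average of the two commutes with conjugation, so it maps $k$ into $k$.
\end{pf}

Let $k\models\Tan$, and let $\lambda^*:k[i]\to k[i]$ be an additive extension of $\lambda$ which commutes with conjugation. We regard $H=k((t^\Gamma))$ as a background model, with $P\subseteq\R((t^\Q))$. Let $H^*$ be defined in the same way as $H_\lambda$, but from the function
\begin{equation}\label{def:Estar}
E^*(z)=\exp\bigl(z+t\lambda^*(\res z)\bigr).
\end{equation}

\begin{lm}\label{untwist}
There is an isomorphism $\sigma:H^*\to H_\lambda$ which fixes $P$ pointwise.
\end{lm}

\begin{pf}
For $z\in\Fin(k[i])$ put $\nu(z)=\lambda(\st z)-\lambda^*(z)$. This map is additive, vanishes on $\CC$ and commutes with conjugation.

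Call an $\R$-algebra homomorphism $s:k\to k[[t]]$ a {\em lift} if $s(a)\equiv a\pmod t$ for all $a$, and $s$ commutes with $f$ and $g$ on $\Fin(k)$. We extend lifts $\CC$-linearly to $k[i]$ and put
$$R_s(z)=\frac{s(e^z)}{\exp\bigl(s(z)+t\,s(\nu(z))\bigr)}\in1+t\,k[i][[t]],\qquad z\in\Fin(k[i]).$$
The map $R_s$ takes sums to products, equals $1$ on $\CC$ and commutes with conjugation. We first find a lift with $R_s=1$.

Let $s_1$ be the inclusion. Suppose that $s_n$ is a lift with $R_{s_n}\equiv1\pmod{t^n}$, and write $R_{s_n}(z)\equiv1-t^nc(z)\pmod{t^{n+1}}$. Then $c$ satisfies the assumptions of Lemma \ref{defect}. Let the resulting derivation $D$ act on $k[[t]]$ coefficientwise, and put
$$\theta=\sum_{j\geq0}t^{nj}D^j/j!,\qquad s_{n+1}=\theta\circ s_n.$$
The map $\theta$ is an $\R$-algebra automorphism of $k[[t]]$.

Let $F\in\{f,g\}$. We have $D(F^{(j)}(a))=F^{(j+1)}(a)\,Da$ for all $a\in\Fin(k)$. For $j=0$ this is the choice of $D$, and for $j\geq1$ it holds because $F^{(j)}$ is a rational function of $x$ and $\sqrt{1+x^4}$. By \eqref{taylor} the same identities hold for finite $a\in k[[t]]$. So $\theta$ commutes with $F$, by Fa\`a di Bruno's formula, and $s_{n+1}$ is a lift. Modulo $t^{n+1}$ we have $s_{n+1}(a)\equiv s_n(a)+t^nDa$, and therefore
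$$R_{s_{n+1}}(z)\equiv R_{s_n}(z)\bigl(1+t^n(D(e^z)/e^z-Dz)\bigr)\equiv1.$$
The $s_n$ converge $t$-adically to a lift $s$ with $R_s=1$.

Now define $\sigma(\sum_\gamma a_\gamma t^\gamma)=\sum_\gamma s(a_\gamma)t^\gamma$. This is a field embedding of $H$ into itself. It respects infinite sums, fixes $\R((t^\Q))$ and preserves leading terms, hence also the order and $\st$. As $H$ is an immediate extension of the spherically complete field $\sigma(H)$, the map $\sigma$ is onto. Since $s$ commutes with $f$, $g$ and their derivatives, $\sigma$ commutes with $f$ and $g$ by \eqref{taylor}. Finally, for $z\in\Fin(k[i])$ and $w(\epsilon)>0$,
\begin{align*}
\sigma(E^*(z+\epsilon))&=s(e^z)\exp\bigl(\sigma(\epsilon)+t\,s(\lambda^*(z))\bigr)\\
&=\exp\bigl(s(z)+\sigma(\epsilon)+t\,s(\nu(z)+\lambda^*(z))\bigr)\\
&=\exp\bigl(\sigma(z+\epsilon)+t\lambda(\st z)\bigr)=E(\sigma(z+\epsilon)).
\end{align*}
So $\sigma$ is the required isomorphism.
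\end{pf}

\begin{pro}\label{pro:restricted}
For every background model $N$, the structure $N_\lambda$ is an o-minimal elementary extension of $P_\lambda$.
\end{pro}

\begin{pf}
The structure $P_\lambda$ is definable in the tame pair $(P,\R)$ expanded by $\lambda$ and $t$. Let $(Q,k,\lambda^*)$ be a saturated elementary extension of this expanded pair. The same formulas, that is, \eqref{def:Estar}, define on $Q$ a saturated elementary extension $Q^*$ of $P_\lambda$. Take a saturated $\Gamma$, and let $H$, $H^*$ and $\sigma$ be as above. By Lemma \ref{cuts}, $H$ is a saturated background model.

In both $Q$ and $H$ we have $0<t<k^{>0}$, so we may identify the two copies of $k\gen{t}$. This field lies in $k((t^\Q))$, and so its value group for $w$ is $\Q$. Let $x\in Q$. Apply Lemma \ref{cuts} ii), with $Q$ valued by the convex hull of $k$. We get $y\in H$ with the same cut over $k\gen{t}$ as $x$. By Lemma \ref{tame},
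$$(Q,k,\lambda^*,t,x)\equiv(H,k,\lambda^*,t,y).$$
So the type of $x$ over $P$ in $Q^*$ equals that of $y$ in $H^*$, which equals that of $\sigma(y)$ in $H_\lambda$. By Lemma \ref{homog} b), the last type depends only on the cut of $\sigma(y)$ over $P$, and this is the cut of $x$. By \ref{omin}, $P_\lambda$ is o-minimal.

The argument also shows that $P_\lambda\preceq H_\lambda$. With Lemma \ref{homog} b), this proves the proposition for saturated $N$.

An arbitrary $N$ has an $|N|^+$-saturated extension $N'\models\Tan$. The cut over $N$ of any $x\in N'\setminus N$ has another realization in $N'$. By Lemma \ref{homog} b), that realization has the same type over $N$ in $N'_\lambda$ as $x$. Hence $N$ is definably closed in $N'_\lambda$, and $N_\lambda\preceq N'_\lambda$.
\end{pf}

It remains to pass to the total exponential. The next lemma adapts the argument of \cite{Res93} and \cite[Section 4]{DMM94}.

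\begin{lm}\label{extension}
Let $K$ be a saturated background model. Let $E:(K,+)\to(K^{>0},\cdot)$ be an increasing isomorphism which is given by \eqref{def:E} on $\Fin(K)$ and satisfies $E(x)>x$ for all $x$. Let $\Log$ be its inverse. Call a small background model $M\preceq K$ {\em closed} if it is closed under $E$ and $\Log$.

Then elements with the same cut over a closed model have the same type over it in $(K_\lambda,E)$.
\end{lm}

\begin{pf}
Call a $\Tan$-isomorphism over $P$ between small background models in $K$ {\em logarithmic} if its domain is closed under $\Log$ and it commutes with $\Log$. Let $\phi:M\to M'$ be a logarithmic isomorphism of closed models, let $x\in K\setminus M$, and let $x'$ realize the image under $\phi$ of the cut of $x$. We shall extend $\phi$ to a logarithmic isomorphism of closed models which sends $x$ to $x'$. By saturation and Lemma \ref{homog} a), such maps then form a back-and-forth system for $(K_\lambda,E)$, and the lemma follows.

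If $u>0$ and $v(u)=0$, then $\Log u=\log u-t\lambda(\st\log u)$. This element lies in $P\gen{u}$ and is preserved by $\Tan$-embeddings over $P$. Hence:
\begin{quote}
$(*)$ To check that a map is logarithmic, it suffices to consider $\Log$ on a set of positive elements whose values span the value group of the domain over $\Q$.
\end{quote}

1) {\em Adjoining $x$.} Put $z_0=x$. Given $z_n\notin M$, stop if $vM\gen{z_n}=vM$. Otherwise use (V2) to choose $a_n\in M$ such that $y_n=|z_n-a_n|$ has $v(y_n)\notin vM$, and put $z_{n+1}=\Log y_n\notin M$. Define $z_n'$ and $y_n'$ from $x'$ by the same formulas, with $\phi(a_n)$ in place of $a_n$. As $M$ and $M'$ are closed, $\phi$ takes the cuts of $z_n,y_n$ to those of $z'_n,y'_n$.

For every $a\in M$, the difference $z_{n+1}-a$ is infinite, since otherwise $v(y_n)=v(E(a))\in vM$. So if $y_{n+1}$ is defined, it is infinite. Also $|z_{n+1}-a|\geq y_{n+1}/2$ for all $a\in M$, because $v(y_{n+1})\notin vM$. Taking $a=\Log m$ with $m\in M^{>0}$, we get
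$$\max(y_n/m,\,m/y_n)\geq E(y_{n+1}/2)>y_{n+1}^r\qquad\text{for all } r\in\N.$$
The last inequality follows from $E(y)=E(y/l)^l>(y/l)^l$, for $y>0$ and integers $l\geq1$. Consequently
\begin{equation}\label{dominate}
|v(y_n/m)|>r\,|v(y_l)|\qquad\text{for all } l>n,\ r\in\N,\ m\in M^{>0}.
\end{equation}
The same holds for the primed elements over $M'$.

Suppose that the sequence stops at $z_n$. Extend $\phi$ by $z_n\mapsto z_n'$, which does not enlarge the value group. Then adjoin $y_{n-1},\dots,y_0$ in this order. When $y_j$ is to be adjoined, the value group is $vM\oplus\bigoplus_{j<l<n}\Q\,v(y_l)$. By \eqref{dominate}, $v(y_j)$ is not in this group, and its position in the group is determined by the cut of $y_j$ over $M$. So the cuts of $y_j$ and $y_j'$ correspond, and we may send $y_j$ to $y'_j$. By (V2), the value group grows exactly by $\Q\,v(y_j)$.

If the sequence does not stop, the same argument gives extensions of $\phi$ to $M\gen{y_n,\dots,y_0}$ for all $n$. They are compatible, and we take their union.

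In both cases the new map sends each $z_j$ to $z_j'$. In particular it sends $x$ to $x'$ and $\Log y_j$ to $\Log y_j'$. It is logarithmic by $(*)$.

2) {\em Closing under $E$.} Let $\phi_1:M_1\to M_1'$ be logarithmic, and let $b\in M_1$ with $E(b)\notin M_1$. Then $v(E(b))\notin vM_1$. Indeed, if $v(E(b))=v(m)$ with $m\in M_1^{>0}$, then $b-\Log m$ is finite and $E(b)=mE(b-\Log m)\in M_1$.

An element $m\in M_1^{>0}$ compares with $E(b)$ as $\Log m$ compares with $b$. So the cuts of $E(b)$ and $E(\phi_1(b))$ correspond, and we may extend $\phi_1$ by $E(b)\mapsto E(\phi_1(b))$. The extension is logarithmic by (V2) and $(*)$. Repeating this step and taking unions, we reach a small domain closed under $E$. Its image is then closed as well.
\end{pf}

Putting the two parts together, we obtain the main result of this section.

\begin{thm}\label{thm:omin}
For every background model $N\models\Tanexp$, every twist $\lambda$ and every choice of zeroes $O$, the structure $\mathcal N$ of \ref{total} is o-minimal. In particular, $(N,E)$ is an o-minimal EXP-field.
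\end{thm}

\begin{pf}
We use special models \cite[Section 5.1]{CK90}. A structure of cardinality $\mu$ is special if it is the union of an elementary chain of $\beta^+$-saturated structures, indexed by the cardinals $\beta<\mu$. Elementarily equivalent special structures of the same cardinality are isomorphic.

Let $\mu>|N|$ be a strong limit cardinal of cofinality greater than $2^{\aleph_0}$. Take a special $\mathcal N'\succeq\mathcal N$ and a special background model $K=\bigcup_\beta K_\beta$, both of cardinality $\mu$. Both are saturated, and we may assume that all $K_\beta$ are saturated background models. The structures $(K_\beta)_\lambda$ form an elementary chain by Lemma \ref{homog} b). Each is o-minimal by Proposition \ref{pro:restricted}, and hence $\beta^+$-saturated by \ref{omin}. So $K_\lambda$ is special.

The reduct of $\mathcal N'$ to the restricted functions is special too. By Proposition \ref{pro:restricted} it is elementarily equivalent to $K_\lambda$ over $P$, so the two are isomorphic over $P$. We may therefore assume that $\mathcal N'=(K_\lambda,E)$. By Lemma \ref{laws}, the function $E$ satisfies the assumptions of Lemma \ref{extension}; formula \eqref{def:E} extends from $[-1,1]$ to $\Fin(K)$ by the functional equation.

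Every finite set of parameters lies in a closed model. By Lemma \ref{extension} and \ref{omin}, $\mathcal N'$ is o-minimal, and hence so is $\mathcal N$.
\end{pf}

\begin{rmk}
The background exponential has to be left out of $\mathcal N$. If $\lambda$ does not vanish on $\R$, then $E/\exp$ is locally constant and takes infinitely many values on $[0,1]$. So no o-minimal structure defines both functions.
\end{rmk}

\section{Schanuel's Conjecture}\label{sect:schanuel}

We now choose the twist so as to destroy any counterexample to Schanuel's Conjecture. Let $B$ be a basis of $\R$ over $\Q$. Take real numbers $\alpha_b,\beta_b$, for $b\in B$, which together are algebraically independent over $\Q$, and put
\begin{equation}\label{generic}
\lambda(b)=\alpha_b,\qquad\lambda(ib)=i\beta_b.
\end{equation}
This twist sends $\Q$-linearly independent complex numbers to linearly independent rational linear forms in the $\alpha_b$ and $i\beta_b$. Hence it sends them to algebraically independent numbers.

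For the rest of the paper, $\mathcal N$ is built from this twist and a saturated $N\models\Tanexp$. By Theorem \ref{thm:omin} and \ref{omin}, $\mathcal N$ is o-minimal and saturated.

\begin{thm}\label{thm:schanuel}
\begin{enumerate}[1)]
\item If $z_1,\dots,z_n\in N+i\Fin(N)$ are linearly independent over $\Q$, then
$$\td_\Q\Q\bigl(z_1,\dots,z_n,E(z_1),\dots,E(z_n)\bigr)\geq n.$$
In particular, the o-minimal EXP-field $(N,E)$ satisfies Schanuel's Conjecture.
\item Let $m\in\N$, and let $V$ be a subvariety of affine $2n$-space, defined over $\Q$, with $\dim V<n$. Then there are finitely many non-zero linear forms over $\Q$ such that one of them vanishes at each $\vec z\in N[i]^n$ with $|\mathrm{Im}\,z_j|\leq m$ for all $j$ and $(\vec z,E(\vec z))\in V$.
\end{enumerate}
\end{thm}

\begin{pf}
1) Put $u_j=\tau(z_j)$. The $u_j$ are linearly independent, $E(z_j)=e^{u_j}$ and $u_j-z_j\in\CC t$. An invertible rational linear change of the $z_j$ does not affect the transcendence degree. So we may assume that $u_1,\dots,u_r\in\CC$ and that $u_{r+1},\dots,u_n$ are linearly independent modulo $\CC$.

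For $j\leq r$ we have $z_j=u_j-t\lambda(u_j)\in\CC[t]$. Let $p\neq0$ be a polynomial over $\Q$ of degree $d$, with leading homogeneous part $p_d$. The coefficient of $t^d$ in $p(z_1,\dots,z_r)$ is $\pm p_d(\lambda(u_1),\dots,\lambda(u_r))$, which is non-zero by the choice of $\lambda$. As $t$ is transcendental over $\CC$, the elements $z_1,\dots,z_r$ of $\CC(t)$ are algebraically independent over $\Q$.

If $r<n$, then by \eqref{ax} the elements $u_j,e^{u_j}$ with $j>r$ have transcendence degree at least $n-r+1$ over $\CC$. So they have transcendence degree at least $n-r$ over $\CC(t)$. Over $\CC(t)$ they generate the same field as the $z_j,E(z_j)$ with $j>r$. Adding the two bounds gives $n$.

2) The set of such $\vec z$ is definable in $\mathcal N$. By 1), it is covered by the countably many rational hyperplanes through the origin. By saturation, finitely many of them suffice.
\end{pf}

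Part 2) is the uniform version of the conjecture. Over the reals, Kirby and Zilber \cite{KZ06} derived such a version from $\SCR$. We can now determine the strength of the Transfer Conjecture.

\begin{thm}\label{thm:transfer}
The following are equivalent:
\begin{enumerate}[1)]
\item Schanuel's Conjecture holds for real numbers.
\item The theory of definably complete EXP-fields is complete.
\item Every o-minimal EXP-field is elementarily equivalent to $\R_{\exp}$.
\item The prime model of $\mathrm{Th}(\R_{\exp})$ embeds in every o-minimal EXP-field.
\item Every existential sentence true in $\R_{\exp}$ holds in every o-minimal EXP-field.
\end{enumerate}
\end{thm}

\begin{pf}
The implication 1) $\Rightarrow$ 2) is the theorem of Berarducci and Gallinaro \cite{BG26}, which we use nowhere else. The implications 2) $\Rightarrow$ 3) $\Rightarrow$ 4) $\Rightarrow$ 5) are immediate.

Suppose that 1) fails for a linearly independent tuple $\vec a\in\R^n$. Then $(\vec a,e^{\vec a})$ lies on a variety $V$ over $\Q$ of dimension less than $n$. Let $\ell_1,\dots,\ell_q$ be the linear forms given by Theorem \ref{thm:schanuel} 2) for $V$ and $m=0$. The existential sentence
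$$(\exists\vec x)\bigl((\vec x,E(\vec x))\in V\ \wedge\ \ell_1(\vec x)\cdots\ell_q(\vec x)\neq0\bigr)$$
is true in $\R_{\exp}$, with witness $\vec a$. It is false in the o-minimal EXP-field $(N,E)$. So 5) fails.
\end{pf}

The same argument applies to complex numbers.

\begin{thm}\label{thm:complex}
Consider o-minimal structures consisting of an EXP-field and functions $S,C$ on $[-1,1]$ with $S'=C$, $C'=-S$, $S(0)=0$ and $C(0)=1$. If all of them are elementarily equivalent, then Schanuel's Conjecture holds for complex numbers.
\end{thm}

\begin{pf}
Let $\vec a\in\CC^n$ be a counterexample, and let $V$ be a variety over $\Q$ of dimension less than $n$ containing $(\vec a,e^{\vec a})$. Take an integer $m\geq1$ bounding all $|\mathrm{Im}\,a_j|$. For $|y|\leq m$ we have $E(x+iy)=E(x)\bigl(C(y/m)+iS(y/m)\bigr)^m$. So the conclusion of Theorem \ref{thm:schanuel} 2), with its finitely many forms, is a sentence about $E$, $S$ and $C$. It holds in $\mathcal N$ and fails in the real structure, which is o-minimal as a reduct of the real model of $\Tanexp$.
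\end{pf}

Theorem \ref{thm:schanuel} does not decide Tarski's problem even for $(N,E)$. If $\SCR$ is false, a constant which vanishes in $\R_{\exp}$ may become a non-zero infinitesimal, and numerical approximation will not reveal its sign.

\begin{open}
Can one prove, without any conjecture from transcendence theory, that some o-minimal EXP-field has a decidable theory?
\end{open}

\section{Violation of Legendre's relation}\label{sect:legendre}

The Transfer Conjecture has an analogue for any Pfaffian chain with rational coefficients and rational initial values: do o-minimality and the differential equations determine the theory? For $\exp$, a counterexample would require an unexpected relation between its values. For elliptic integrals a suitable relation is classical, and we obtain an unconditional answer.

Consider the Pfaffian system
\begin{equation}\label{system}
p'=-2x^3p^3,\qquad q'=-2xq^2,\qquad f'=p,\qquad g'=(1+x^4)pq^2,\qquad h'=q,
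\end{equation}
with $p(0)=q(0)=1$ and $f(0)=g(0)=h(0)=0$. Its real solution consists of $p=(1+x^4)^{-1/2}$, $q=(1+x^2)^{-1}$, the integrals $f,g$ of Section \ref{sect:construction}, and $h=\arctan$.

Let $\mathbf K$ and $\mathbf E$ be the complete elliptic integrals of the first and second kind with modulus $1/\sqrt2$. The substitution $s=\tan(\vartheta/2)$ gives $1-\frac12\sin^2\vartheta=(1+s^4)/(1+s^2)^2$, and so $\mathbf K=2f(1)$ and $\mathbf E=2g(1)$. Legendre's relation $2\mathbf E\mathbf K-\mathbf K^2=\pi/2$ \cite[Chapter XXII]{WW27} therefore reads
\begin{equation}\label{legendre}
h(1)=4f(1)g(1)-2f(1)^2.
\end{equation}

\begin{thm}\label{thm:legendre}
There is an o-minimal expansion of a real closed field by total differentiable functions $p,q,f,g,h$ which satisfy \eqref{system} and its initial conditions, but not \eqref{legendre}. In particular, the theory of definably complete ordered fields with a solution of this initial value problem is incomplete.
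\end{thm}

\begin{pf}
We define the five functions in $\mathcal N$. The functions $p$ and $q$ are semialgebraic, and $f$ and $g$ are given on $[-1,1]$. By Lemma \ref{laws}, the function $S/C$ has derivative $1+(S/C)^2$ on $[-1,1]$. It is odd, and its value at $1$ is infinitely close to $\tan1>1$. By o-minimality it is increasing and its image contains $[-1,1]$. Let $h$ be its inverse on $[-1,1]$. Then $h'=q$ and $h(0)=0$.

The prescribed derivative of each $F\in\{f,g,h\}$ is even and satisfies $F'(1/x)/x^2=F'(x)$. So we may extend $F$ by $F(x)=2F(1)-F(1/x)$ for $x>1$ and by $F(-x)=-F(x)$. This gives a total solution of \eqref{system} which is definable in $\mathcal N$, and hence generates an o-minimal structure.

The values $f(1)$ and $g(1)$ are the usual real numbers, so the right-hand side of \eqref{legendre} is $\pi/4$. On the other hand, $\lambda(i\pi/4)=i\beta$ for some real $\beta$, and $\beta\neq0$ because the twist \eqref{generic} is injective. By \eqref{def:E}, $E\bigl(i(\pi/4-t\beta)\bigr)=e^{i\pi/4}$. Hence $h(1)=\pi/4-t\beta\neq\pi/4$.
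\end{pf}

\begin{thebibliography}{DMM94}

\bibitem[Ax71]{Ax71} J.~Ax, \emph{On Schanuel's conjectures}, Ann. of Math. (2) \textbf{93} (1971), 252--268.

\bibitem[BG26]{BG26} A.~Berarducci and F.~Gallinaro, \emph{On the elementary theory of the real exponential field}, arXiv:2603.08365 (2026).

\bibitem[BS04]{BS04} A.~Berarducci and T.~Servi, \emph{An effective version of Wilkie's theorem of the complement and some effective o-minimality results}, Ann. Pure Appl. Logic \textbf{125} (2004), 43--74.

\bibitem[CK90]{CK90} C.~C. Chang and H.~J. Keisler, \emph{Model theory}, 3rd ed., North-Holland, 1990.

\bibitem[DL95]{DL95} L.~van den Dries and A.~H. Lewenberg, \emph{$T$-convexity and tame extensions}, J. Symbolic Logic \textbf{60} (1995), 74--102.

\bibitem[DMM94]{DMM94} L.~van den Dries, A.~Macintyre and D.~Marker, \emph{The elementary theory of restricted analytic fields with exponentiation}, Ann. of Math. (2) \textbf{140} (1994), 183--205.

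\bibitem[FK21]{FK21} A.~Fornasiero and E.~Kaplan, \emph{Generic derivations on o-minimal structures}, J. Math. Log. \textbf{21} (2021).

\bibitem[FS10]{FS10} A.~Fornasiero and T.~Servi, \emph{Definably complete Baire structures and Pfaffian closure}, Fund. Math. \textbf{209} (2010), 215--241.

\bibitem[GK16]{GK} P.~Glivick\'y and V.~Kala, \emph{Fermat's Last Theorem and Catalan's Conjecture in weak exponential arithmetics}, arXiv:1602.03580 (2016).

\bibitem[Hie13]{Hie13} P.~Hieronymi, \emph{An analogue of the Baire category theorem}, J. Symbolic Logic \textbf{78} (2013), 207--213.

\bibitem[HP07]{HP07} E.~Hrushovski and Y.~Peterzil, \emph{A question of van den Dries and a theorem of Lipshitz and Robinson; not everything is standard}, J. Symbolic Logic \textbf{72} (2007), 119--122.

\bibitem[Kir10]{Kir10} J.~Kirby, \emph{Exponential algebraicity in exponential fields}, Bull. Lond. Math. Soc. \textbf{42} (2010), 879--890.

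\bibitem[KZ06]{KZ06} J.~Kirby and B.~Zilber, \emph{The uniform Schanuel conjecture over the real numbers}, Bull. London Math. Soc. \textbf{38} (2006), 568--570.

\bibitem[Kra19]{Kra19} L.~S. Krapp, \emph{Value groups and residue fields of models of real exponentiation}, J. Log. Anal. \textbf{11} (2019); arXiv:1803.03153.

\bibitem[Kra24]{Kra24} L.~S. Krapp, \emph{Embedding the prime model of real exponentiation into o-minimal exponential fields}, Bull. Lond. Math. Soc. \textbf{56} (2024).

\bibitem[Kuh00]{Kuh00} S.~Kuhlmann, \emph{Ordered exponential fields}, Fields Institute Monographs 12, Amer. Math. Soc., 2000.

\bibitem[LR06]{LR06} L.~Lipshitz and Z.~Robinson, \emph{Overconvergent real closed quantifier elimination}, Bull. London Math. Soc. \textbf{38} (2006), 897--906.

\bibitem[MW96]{MW96} A.~Macintyre and A.~J. Wilkie, \emph{On the decidability of the real exponential field}, Kreiseliana, A~K~Peters, 1996, 441--467.

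\bibitem[MS94]{MS94} D.~Marker and C.~Steinhorn, \emph{Definable types in o-minimal theories}, J. Symbolic Logic \textbf{59} (1994), 185--198.

\bibitem[Res93]{Res93} J.-P. Ressayre, \emph{Integer parts of real closed exponential fields}, Arithmetic, proof theory, and computational complexity, Oxford Univ. Press, 1993, 278--288.

\bibitem[Shk13]{Shk13} A.~C. Shkop, \emph{Real closed exponential subfields of pseudo-exponential fields}, Notre Dame J. Form. Log. \textbf{54} (2013), 591--601.

\bibitem[WW27]{WW27} E.~T. Whittaker and G.~N. Watson, \emph{A course of modern analysis}, 4th ed., Cambridge Univ. Press, 1927.

\bibitem[Wil96]{Wil96} A.~J. Wilkie, \emph{Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function}, J. Amer. Math. Soc. \textbf{9} (1996), 1051--1094.

\bibitem[Zil05]{Zil05} B.~Zilber, \emph{Pseudo-exponentiation on algebraically closed fields of characteristic zero}, Ann. Pure Appl. Logic \textbf{132} (2005), 67--95.

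\end{thebibliography}

\end{document}
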